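\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sw}{sw}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sel}{\widetilde{\mathrm{Sel}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
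\newcommand{\cR}{\mathcal R}
\newcommand{\bB}{\mathbf B}
\newcommand{\bK}{\mathbf K}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}

\title[The Main Conjecture over Ramified Towers]{The Main Conjecture for Abelian Varieties over Ramified Towers of Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{BP}, Bley and Popescu proved an equivariant main conjecture for Ritter--Weiss modules over a non-Noetherian Iwasawa algebra. In this paper, we prove the corresponding theorem for a semistable abelian variety over a global function field of odd characteristic $p$. The tower may be wildly ramified at any finite set of ordinary places, and its Galois group, which is only required to have an open pro-$p$ subgroup, may be non-abelian and of infinite rank. We show that the dual of the extended Selmer group is presented by a square matrix over the Iwasawa algebra whose determinants at Artin representations are the normalized central $L$-values. This constructs the $p$-adic $L$-function and proves the main conjecture, with no hypothesis on $\mu$-invariants or Tate--Shafarevich groups. In Appendix B we deduce the classical main conjecture for ramified $\Zp^d$-extensions, including the case of all ordinary elliptic curves when $p\geq5$.
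\end{abstract}

\maketitle
\tableofcontents

\section{Preliminaries}

We begin by defining the two sides of the main conjecture and collecting some facts about group rings. We then review earlier work and state our result, Theorem \ref{main}.

\subsection{Ordinary Places and Special Values}
Let $p$ be an odd prime, $K$ a global function field of characteristic $p$, and $X$ its smooth projective curve. All degrees are computed over $\Fp$. A place $v$ has residue field $k_v$ of order $q_v=p^{d_v}$, inertia group $I_v$ and arithmetic Frobenius $\Fr_v$.

Let $A/K$ be a semistable abelian variety of dimension $g$, let $\mathcal N$ be its N\'eron model, and let $\cA$ be the identity component of $\mathcal N$. A place $v$ is \emph{ordinary} if the abelian part of $\cA_{k_v}$ is ordinary; bad reduction is allowed. We fix a finite nonempty set $S$ of ordinary places, and a finite set $\Sigma$ disjoint from $S$ such that $Z=S\cup\Sigma$ contains the bad places. Put $\cE=\Lie(\cA)(-\Sigma)$.

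The ordinary places outside $\Sigma$ form an open subset $X^o$ of $X$. Over $X^o-S$ there is an exact sequence
\begin{equation}\label{ord}
0\to\cG^+\to A[p^\infty]\to\cG^-\to0,\qquad \cG^+=\mathbb V^+\otimes\mu_{p^\infty},\quad \cG^-=\mathbb V^-\otimes\Qp/\Zp,
\end{equation}
where $\mathbb V^\pm$ are lisse $\Zp$-sheaves of rank $g$ on all of $X^o$. Here $\cG^+$ is the $p$-divisible group of the formal group of $\cA$, and $\cG^-$ is Cartier dual to its analogue for the dual abelian variety. For $v\in S$, exactly $g$ reciprocal roots $\alpha_{v,1},\dots,\alpha_{v,g}$ of the Euler polynomial $P_v(A,x)$ are $p$-adic units. They are the eigenvalues of geometric Frobenius on $\mathbb V^+_v$.

Let $\rho$ be an Artin representation over $\overline{\mathbb Q}_p$, with Artin and Swan exponents $a_v(\rho)$ and $\sw_v(\rho)$. Put $P_v(\rho,x)=\det(1-x\Fr_v\mid\rho^{I_v})$. In the variable $t=p^{-s}$, we have the rational functions
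\[
L(\rho,t)=\prod_vP_v(\rho,t^{d_v})^{-1},\qquad L_Z(A,\rho,t)=\prod_{v\notin Z}\prod_\beta P_v(\rho,\beta t^{d_v})^{-1},
\]
where $\beta$ runs over the reciprocal roots of $P_v(A,x)$. A subscript always indicates omitted Euler factors. The functional equation $L(\rho,t)=\varepsilon(\rho,t)L(\rho^\vee,1/pt)$ defines a monomial $\varepsilon(\rho,t)$. We set
\begin{equation}\label{Lvalue}
\cL(\rho,T)=\frac{L_Z(A,\rho,T/p)}{p^{\deg\cE\cdot\dim\rho}\,\varepsilon(\rho,T/p)^{g}}\,
\prod_{v\in S}\prod_{i=1}^g\alpha_{v,i}^{-a_v(\rho)}\,
\frac{P_v(\rho^\vee,\alpha_{v,i}^{-1}T^{-d_v})}{P_v(\rho,\alpha_{v,i}q_v^{-1}T^{d_v})}.
\end{equation}
For reasons of weight there is no pole at $T=1$, which is the point $s=1$. We write $\cL(\rho)=\cL(\rho,1)$. This value has the shape predicted over number fields in \cite{CFKSV}.

\subsection{The Selmer Module}
Let $\cA^\Sigma$ be the \'etale sheaf of sections of $\cA$ that vanish along $\Sigma$. The complex $\mathcal F_n=[\cA^\Sigma\xrightarrow{p^n}\cA^\Sigma]$, placed in degrees $0$ and $1$, computes the flat cohomology of $\cA[p^n]$ relative to $\Sigma$.

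Let $F/K$ be finite, Galois and unramified outside $S$, with curve $\pi\colon Y\to X$. We also write $S,\Sigma,Z$ for their reduced preimages in $Y$. With $\fib=\cone[-1]$, put
\[
C_n(F)=\fib\Big(R\Gamma(Y-S,\mathcal F_n)\to\bigoplus_{w\mid S}R\Gamma(F_w,\cG^-[p^n])\Big).
\]
This is the Selmer complex with Greenberg's local conditions at $S$; compare \cite{Nek}. Its $H^1$ classifies $\cA[p^n]$-torsors on $Y-S$, together with a trivialization over $\Sigma$ and trivializations of the induced $\cG^-[p^n]$-torsors over the fields $F_w$.

\begin{definition}
For a Galois extension $L/K$ unramified outside $S$, let $\Sel(L)=\varinjlim_{F\subset L,\,n}H^1(C_n(F))$. Let $\nabla(L)$ be its Pontryagin dual, with the contragredient Galois action.
\end{definition}

The relation with the classical Selmer group is given by \eqref{compare} below.

\begin{lemma}\label{control}
We have $H^0(C_n(F))=0$ and $H^1(C_n(F))=\Sel(F)[p^n]$. For $F\subset L$, we have $\nabla(L)_{\Gal(L/F)}=\nabla(F)$.
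\end{lemma}
\begin{proof}
For any $w\mid S$, the group $H^0(C_n(F))$ embeds in $\cG^+[p^n](F_w)$, which is zero because $\cG^+$ is connected. The other claims follow from the triangles $C_n\to C_{n+m}\to C_m$ and from the Hochschild--Serre spectral sequence.
\end{proof}

\subsection{Determinants and Cohomological Triviality}
Let $G$ be a finite group with Sylow $p$-subgroup $G_p$. Put $R=\Zp[G]$ and $\cR=R[[T-1]]$, and let $\mathcal Q$ be the fraction field of $\Zp[[T-1]]$. An endomorphism $f$ of a finitely generated $\mathcal Q[G]$-module $N$ defines a function on representations of $G$,
\[
\Det(f)\colon\rho\longmapsto\det\big(f\mid\Hom_G(\rho,\overline{\mathbb Q}_p\otimes N)\big).
\]
If $f$ is right multiplication by a matrix $\Theta$ on row vectors, then $\Det(f)(\rho)=\det\rho(\Theta)$. For two functions of $\rho$, we write $f\sim f'$ if $f=\Det(u)f'$ for some $u\in\cR^\times$. Since $\cR$ is semilocal, every element of $K_1(\cR)$ is represented by such a unit.

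All our complexes have bounded cohomology. We call a complex \emph{finite} if its cohomology groups are finite. Let $M$ be a perfect complex over $\cR$ with $\mathcal Q\otimes M$ acyclic. Projective $\cR$-modules are determined by their characters \cite[\S16]{Serre}, so the even and odd parts of $M$ are isomorphic. Hence the Whitehead torsion \cite{Milnor} of $M$ gives a function $\ch(M)$, well defined up to $\sim$. It is multiplicative in exact triangles. If $f,f'\colon M\to N$ are maps of perfect complexes that become isomorphisms over $\mathcal Q$, then
\begin{equation}\label{torsion}
\ch(\fib f)\big/\ch(\fib f')\sim\prod_i\Det\big(ff'^{-1}\mid\mathcal Q\otimes H^i(N)\big)^{(-1)^{i+1}}.
\end{equation}
For a finite perfect complex $M$ over $R$ we put $\ch(M)=\ch(\cR\otimes_R M)$. In particular $\ch$ is defined on $K_0(\Fp[G])$, and $\ch(\Fp[G])(\rho)=p^{\dim\rho}$. Recall also that the Cartan map $K_0(\Fp[G])\to G_0(\Fp[G])$ is injective \cite[\S16]{Serre}.

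A complex $M$ of $R$-modules, not necessarily finitely generated, is \emph{cohomologically trivial} (c.t.) if $H^i(G_p,M)=0$ for $i\gg0$. These groups are killed by $|G_p|$, so it suffices to test $M\otimes^L\Fp$. Applying \cite[VI.8]{Brown} to a high syzygy, we see that $M$ is c.t.\ if and only if it is quasi-isomorphic to a bounded complex of free modules, possibly of infinite rank. The same holds over $\kappa[G]$ for a finite field $\kappa$ of characteristic $p$. For complexes with finitely generated cohomology, c.t.\ means perfect.

\begin{lemma}\label{free}
Let $G$ act on a curve $Y$ over a finite field, or on its henselization along a finite $G$-stable set. Let $j\colon V\to Y$ be a $G$-stable open subscheme on which $G_p$ acts freely. For a complex $\mathcal F$ of $G$-equivariant \'etale $\Fp$-sheaves on $V$, both $R\Gamma(V,\mathcal F)$ and $R\Gamma(Y,j_!\mathcal F)$ are c.t.
\end{lemma}
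\begin{proof}
The complex $\mathcal F$ descends to a complex $\mathcal F'$ on $V/G_p$. The $G_p$-cohomology groups in question are $H^i(V/G_p,\mathcal F')$ and $H^i(Y/G_p,j_!\mathcal F')$, and these vanish for large $i$.
\end{proof}

\subsection{The Theorems of Bley--Popescu and Tan--Trihan--Tsoi}
For Drinfeld modular towers, whose Galois groups are finite extensions of $\Zp^{\aleph_0}$, Bley and Popescu \cite{BP} proved that the Ritter--Weiss module is quadratically presented and that an equivariant $L$-value generates its Fitting ideal. Popescu and Yin \cite{PY} gave a new proof by passing Fitting ideals to the limit. Their argument needs the Fitting ideals at all finite, wildly ramified layers as its input.

Bandini, Bars and Longhi \cite{BBL} raised the problem of a main conjecture for abelian varieties over such towers. In arbitrary dimension, the known main conjectures concern constant ordinary abelian varieties \cite{LLTT1} or everywhere unramified towers \cite{LLTT2,VT}. At finite level, Burns, Kakde and Kim \cite{BKK} proved an equivariant Birch and Swinnerton-Dyer formula for semistable $A$ and tame extensions, assuming that Tate--Shafarevich groups are finite; see also \cite{KTTT}.

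For ordinary elliptic curves and $\Zp^d$-extensions, Tan \cite{Tan} used modularity to define a $p$-adic $L$-function. He conjectured that it generates the characteristic ideal of the dual Selmer group. The best result so far is the following.

\begin{theorem}[Tan--Trihan--Tsoi \cite{TTT}]\label{TTT}
Tan's conjecture holds for a semistable ordinary elliptic curve and a $\Zp^d$-extension $L/K$ under the following hypothesis. If $L_0/K$ is the constant $\Zp$-extension, then the $\mu$-invariant of the $p$-adic $L$-function for $LL_0/K$ is unchanged by specialization to $L_0/K$.
\end{theorem}

We shall prove the following.

\begin{theorem}\label{main}
Let $L/K$ be a Galois extension, unramified outside $S$, whose group $\Gamma$ has an open pro-$p$ subgroup. Put $\Lambda=\Zp[[\Gamma]]$. Then there is a square matrix $\Theta\in M_a(\Lambda)$ such that
\[
\nabla(L)\cong\Lambda^a/\Lambda^a\Theta\qquad\text{and}\qquad\det\rho(\Theta)=\cL(\rho^\vee)
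\]
for every Artin representation $\rho$ of $\Gamma$.
\end{theorem}

The module $\nabla(L)$ is neither assumed nor asserted to be torsion. We require $p$ to be odd because the comparison theorem of \cite{TV} is stated under that hypothesis.

The obstacle is that the crystalline cohomology of a wildly ramified cover is not perfect over the group ring. In \S\ref{s2} we measure the resulting error, and show that it is essentially determined by the henselizations at $S$. There $A[p^\infty]$ is an extension of two groups defined over the residue field. These can be moved to a Katz--Gabber cover of the projective line, where the error is an $\varepsilon$-factor.

\section{Pencils. The ``Defect'' is Local}\label{s2}

A \emph{pencil} is a pair of maps $\bP=(\iota,\varphi\colon P^0\to P^1)$ of complexes of $R$-modules. Pencils are complexes of modules over a path algebra, and we work in its derived category. A pencil is c.t.\ if $P^0$ and $P^1$ are. Let $\mathbb P=\mathbb P^1_{\Zp}$, with coordinate $T=T_1/T_0$. A pencil defines a complex of quasi-coherent $\cO_{\mathbb P}[G]$-modules,
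\[
\fib\big(T_0\iota-T_1\varphi\colon P^0\otimes_{\Zp}\cO_{\mathbb P}(-1)\to P^1\otimes_{\Zp}\cO_{\mathbb P}\big),
\]
which we again denote by $\bP$. This construction is exact.

For any complex $M$ of quasi-coherent $\cO_{\mathbb P}[G]$-modules, $M|_0$ and $M|_1$ denote its derived restrictions to the sections $T=0$ and $T=1$. For $c\in\overline{\mathbb F}_p^\times$, we write $M|_c$ for its derived fibre at the closed point $T=c$, a complex over $\Fp(c)[G]$. Thus $\bP|_0=\fib(\iota)$ and $\bP|_1=\fib(\iota-\varphi)$.

\begin{definition}\label{adm}
The complex $M$ is \emph{admissible} if
\begin{enumerate}
\item $M$ has coherent cohomology and $M|_0$ is finite;
\item $M|_c$ is c.t.\ for every $c\in\overline{\mathbb F}_p^\times$.
\end{enumerate}
\end{definition}

Admissible complexes form a triangulated category. Under (1), let $\zeta(M)(\rho)\in\overline{\mathbb Q}_p(T)$ be the rational function with value $1$ at $T=0$ whose divisor on the affine line is $\sum_i(-1)^i[\Hom_G(\rho,\overline{\mathbb Q}_p\otimes\mathcal H^iM)]$. For a pencil,
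\[
\zeta(\bP)=\prod_i\Det\big(1-T\varphi\iota^{-1}\mid\mathcal Q\otimes H^i(P^1)\big)^{(-1)^{i+1}}.
\]
Given (1), condition (2) says that $M$ is perfect over $\cO_{\mathbb P}[G]$ at every closed point other than $0$ and $\infty$. In particular its completion $M\otimes\cR$ at $(p,T-1)$ is perfect. We put $\ch(M)=\ch(M\otimes\cR)$ and define the \emph{defect}
\[
\delta(M)=\ch(M)/\zeta(M).
\]
It is well defined up to $\sim$ and multiplicative in exact triangles.

\begin{theorem}\label{local}
Let $\bB^+\to\bB\to\bB^-$ be an exact triangle of pencils. Let $\bP\to\bB$ and $\bQ^\pm\to\bB^\pm$ be maps from admissible pencils, with c.t.\ cones. Assume that
\begin{enumerate}
\item[(i)] $\bB^-|_0$ and $\bQ^-|_0$ are acyclic;
\item[(ii)] the diagram $\bP|_0\to\bB|_0\leftarrow\bQ^+|_0$ comes from a diagram in the derived category of $\Fp[G]$.
\end{enumerate}
Then $[\bP|_0]-[\bQ^+|_0]\in G_0(\Fp[G])$ is the image of an element $x\in K_0(\Fp[G])$, and
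\[
\delta(\bP)\sim\ch(x)\,\delta(\bQ^+)\,\delta(\bQ^-).
\]
\end{theorem}

No finiteness is required of $\bB$ or $\bB^\pm$. We need three lemmas. The first is the usual Euler characteristic argument, as in \cite{KT,BKK}. The second is familiar from the theory of singularity categories \cite{Orlov}.

\begin{lemma}\label{perfect}
If $E$ is perfect and admissible, then $\delta(E)\sim\ch(E|_0)$.
\end{lemma}
\begin{proof}
The resolution $\cO(-1)\boxtimes\cO(-1)\to\cO$ of the diagonal of $\mathbb P\times\mathbb P$ shows that $E$ comes from a pencil with $P^0=R\Gamma(\mathbb P,E(-1))[1]$ and $P^1=R\Gamma(\mathbb P,E)[1]$. These are perfect over $R$. Apply \eqref{torsion} to $f=\iota-T\varphi$ and $f'=\iota$.
\end{proof}

\begin{lemma}\label{factor}
\begin{enumerate}
\item Every map from an admissible complex $M$ to a c.t.\ pencil factors through a perfect admissible complex.
\item Over $R$ or over $\Fp[G]$, every map from a finite complex to a c.t.\ complex factors through a finite perfect complex.
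\end{enumerate}
\end{lemma}
\begin{proof}
(1) The target is represented by a bounded complex of direct sums of copies of $\cO_{\mathbb P}[G]$ and $\cO_{\mathbb P}(-1)[G]$. This is the filtered union of its subcomplexes consisting of finitely many summands. Since $M$ is coherent and these subcomplexes are uniformly bounded, the map factors through one of them, say $E$.

The support of $M$ misses the point $T=0$ of the generic fibre. So there is a form $f\in\Zp[T_0,T_1]$, of degree $m>0$, that vanishes on the support and has $f(1,0)\neq0$. As $M$ is acyclic on $\{f\ne0\}$, the composite of $M\to E$ with $f^N\colon E\to E(Nm)$ is zero for large $N$. The map therefore factors through $\fib(f^N)$, which is perfect and admissible.

(2) The argument is the same. Over $R$ we use $p$ in place of $f$, and over $\Fp[G]$ the second step is unnecessary.
\end{proof}

Consider maps $U\xrightarrow{u}B\xleftarrow{w}W$ with c.t.\ cones, where $U$ and $W$ are finite. A \emph{roof} is a finite complex $M$ with maps $a\colon M\to U$ and $b\colon M\to W$ that have perfect cones and satisfy $ua=wb$. Its \emph{index} is $\ch(\cone a)/\ch(\cone b)$.

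\begin{lemma}\label{roof}
Over $R$ or over $\Fp[G]$, roofs exist. Over $R$, any two roofs have the same index up to $\sim$.
\end{lemma}
\begin{proof}
Factor $U\to\cone(w)$ through a finite perfect complex $E$, and let $a\colon M\to U$ be the fibre of $U\to E$. Then $ua$ lifts to a map $b\colon M\to W$. The cone of $b$ is finite and c.t., hence perfect.

Composing a roof with a map $M''\to M$ with finite perfect cone does not change the index. Let $(M,a,b)$ and $(M',a',b')$ be two roofs. Passing to the homotopy fibre product of $M$ and $M'$ over $U$, we may assume that $M=M'$ and $a=a'$. Then $w(b-b')=0$. So $b-b'$ factors through the c.t.\ complex $\fib(w)$, and hence through a finite perfect complex $E'$. The two roofs agree on $\fib(M\to E')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\mathbf N^\pm$ be the cone of $\bQ^\pm\to\bB^\pm$. By Lemma \ref{factor}, the composite $\bP\to\bB^-\to\mathbf N^-$ factors through a perfect admissible $E_1$. Put $M_1=\fib(\bP\to E_1)$. Then $M_1\to\bB^-$ lifts to $\bQ^-$, and we put $M_2=\fib(M_1\to\bQ^-)$.

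The cones of $M_1\to\bB$ and $\bQ^-\to\bB^-$ have finite Tor-dimension over $\cO_{\mathbb P}[G]$. By the $3\times3$ lemma, there is a map $M_2\to\bB^+$, compatible with the maps to $\bB$, whose cone also has finite Tor-dimension.

Now factor $M_2\to\mathbf N^+$ through a perfect admissible $E_2$, put $M_3=\fib(M_2\to E_2)$, and lift $M_3\to\bB^+$ to $\bQ^+$. The cone $E_3$ of $M_3\to\bQ^+$ is admissible and of finite Tor-dimension, so it is perfect. Multiplicativity and Lemma \ref{perfect} give
\[
\frac{\delta(\bP)}{\delta(\bQ^+)\delta(\bQ^-)}\sim\frac{\ch(E_1|_0)\ch(E_2|_0)}{\ch(E_3|_0)}.
\]
By (i), the right side is the index of the roof $\bP|_0\leftarrow M_3|_0\to\bQ^+|_0$ over $\bB|_0$. By (ii) and Lemma \ref{roof}, we may compute this index with a roof $(M,a,b)$ over $\Fp[G]$. The element $x=[\cone a]-[\cone b]$ has the required properties.
\end{proof}

\section{The ``One-Slope'' Case}\label{s3}

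In this section $X$ is any smooth projective curve over a finite field, $Z$ is a finite set of its points, and $\pi\colon Y\to X$ is the normalization of $X$ in a $G$-torsor over $X-Z$. The curve $Y$ may be disconnected. Both curves carry the log structure along $Z$.

\subsection{Crystalline pencils}
We use the covariant Dieudonn\'e theory and the twisted syntomic complexes of Kato--Trihan \cite{KT} and Trihan--Vauclair \cite{TV}. Let $D$ be a Dieudonn\'e crystal on $(X,Z)$ with Frobenius $\mathsf F$, and let $W\subset Z$. We write $D(-W)$ for $\pi^*D$ twisted by the ideal of the reduced preimage of $W$.

Embed a small affine \'etale $Y$-scheme into a log smooth scheme over $\Zp$ with a lift of Frobenius. The de Rham complex of $D(-W)$ on the $p$-complete log divided power envelope is $p$-torsion-free. Its map to $(\pi^*\Lie D)(-W)$, placed in degree $0$, has a kernel on which $\mathsf F$ is divisible by $p$. Let $\iota$ be the inclusion of this kernel, and let $\varphi=\mathsf F/p$. Reducing modulo $p^n$ gives a pencil $\cK_n(D(-W))$ of complexes of \'etale sheaves on $Y$.

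To make this strictly functorial, and so $G$-equivariant, we take the filtered colimit over all embeddings given by finite sets of sections of the structure sheaf and of the log structure. The lift of Frobenius raises each coordinate to the power $p$. The transition maps are quasi-isomorphisms, and cohomology can still be computed on any lift of the curve. The construction is exact in $D$ and local for the \'etale topology.

If $V$ is $Y$, or its henselization along the preimage of a subset of $Z$, we put
\[
\bK(V,D(-W))=R\varprojlim_nR\Gamma\big(V,\cK_n(D(-W))\big).
\]
This is a pencil over $R$. We shall use the following facts.

\begin{enumerate}
\item[(C1)] By construction, $\bK(V,D(-W))|_0=R\Gamma(V,(\pi^*\Lie D)(-W))[-1]$.

\item[(C2)] The pencil $\bK(Y,D(-Z))$ has finitely generated cohomology. For the crystals considered here, it computes the compactly supported rigid cohomology of $Y-Z$ after inverting $p$ \cite[\S4]{KT}. By the trace formula \cite{EL}, its $\zeta$-function is $\rho\mapsto L_Z(D,\rho,T/p)$. This equivariant form is also used in \cite{BKK}.

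\item[(C3)] Suppose that $D$ has no pole at $v\in Z$, and has Frobenius eigenvalues $\beta$ there. On a lift with coordinate $z$, the quotient of the de Rham complex of $D$ by that of $D(-v)$ has $H^0=\bigoplus_{y\mid v}D_y$ and $H^1=H^0\,dz/z$. Frobenius acts on these by $\mathsf F$ and $p\mathsf F$. So removing the twist at $v$ multiplies $\zeta$ by
\[
\prod_\beta P_v(\rho,\beta T^{d_v})\big/P_v(\rho,\beta q_v^{-1}T^{d_v}).
\]
\end{enumerate}

\subsection{The defect of a constant group}
Let $k$ be a subfield of the constant field of $X$, of degree $d$ over $\Fp$. Define a rational function $\ell(\rho,\cdot)$ and a monomial $e(\rho,\cdot)$ by
\[
\ell(\rho,T^d)=L_Z(\rho,T),\qquad
e(\rho,T^d)=\varepsilon(\rho,T/p)\prod_{v\in Z}\det\big({-T^{d_v}}\Fr_v\mid\rho^{I_v}\big).
\]

\begin{theorem}\label{oneslope}
Let $\mathbb V$ be a lisse sheaf of free $\Zp$-modules pulled back from $\operatorname{Spec}k$, with geometric Frobenius eigenvalues $\beta_1,\dots,\beta_r$. Let $D^+$ and $D^-$ be the crystals of $\mathbb V\otimes\mu_{p^\infty}$ and $\mathbb V\otimes\Qp/\Zp$. Then $\bK(Y,D^+)$ and $\bK(Y,D^-(-Z))$ are admissible, and
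\[
\delta\big(\bK(Y,D^+)\big)\sim\prod_ie(\rho,\beta_iT^d)^{-1},\qquad
\delta\big(\bK(Y,D^-(-Z))\big)\sim1.
\]
\end{theorem}

For $c\in\overline{\mathbb F}_p^\times$, let $\mathcal S^c(\cdot)$ be the fibre of $\iota-c\varphi$ on $\cK_1(\cdot)\otimes\Fp(c)$. Let $j$ be the inclusion of $Y-Z$ in $Y$. The next lemma is \'etale local, so it holds for every lisse $\mathbb V$.

\begin{lemma}\label{stalks}
\begin{enumerate}
\item On $\cK_n(D^-(-Z))$ the map $\iota$ is an isomorphism. The complex $\mathcal S^c(D^-(-Z))$ has acyclic stalks along $Z$.
\item On $\cK_n(D^+)$ the map $\varphi$ is a quasi-isomorphism. The map $\mathcal S^c(D^+)\to Rj_*j^*\mathcal S^c(D^+)$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
We may work modulo $p$, take $\mathbb V$ trivial of rank one, and use a lift with Frobenius $z\mapsto z^p$.

(1) We have $\Lie D^-=0$. At a point of $Z$, both complexes have stalk $[\mathfrak m\to\Omega^1]$, where $\mathfrak m$ is the maximal ideal of the strict henselization. The map $\varphi$ is $f\mapsto f^p$ on $\mathfrak m$ and zero on $\Omega^1$. By Hensel's lemma, $1-c\varphi$ is bijective on $\mathfrak m\otimes\Fp(c)$.

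(2) The two complexes are $[\cO\xrightarrow{0}\Omega^1(Z)]$ and $[\cO\xrightarrow{d}\Omega^1(Z)]$. We have $\iota=(0,1)$, and $\varphi$ induces the inverse Cartier isomorphism on cohomology sheaves. If we identify these sheaves by $\varphi$, then $\iota-c\varphi$ becomes $-c$ in degree $0$ and $\mathsf C-c$ in degree $1$, where $\mathsf C$ is the Cartier operator. Since $j$ is affine, $Rj_*j^*$ has the same description with arbitrary poles allowed. Finally, $\mathsf C$ is locally nilpotent on $j_*\Omega^1/\Omega^1(Z)$, so $\mathsf C-c$ is bijective on this quotient tensored with $\Fp(c)$.
\end{proof}

For $f=\prod(1-\gamma T)^{\pm1}$, let $f^u$ denote the product of the factors with $|\gamma|_p=1$.

\begin{lemma}\label{unitpart}
If $M$ is admissible and $M|_0$ is acyclic, then $\ch(M)\sim\zeta(M)^u$.
\end{lemma}
\begin{proof}
The support of $M$ misses the section $T=0$, so it is finite over $\Zp$. Hence $M=M'\oplus M''$, where the support of $M''$ specializes to $\infty$, and that of $M'$ specializes to points other than $0$ and $\infty$. Then $M''\otimes\cR=0$, the complex $M'$ is perfect, and $\zeta(M')=\zeta(M)^u$. Apply Lemma \ref{perfect} to $M'$.
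\end{proof}

\begin{lemma}\label{witte}
Let $b\in GL_r(\Zp)$ have eigenvalues $\beta_i$, and let $m\in\mathbb Z$. Then $\prod_i(\ell/\ell^u)(\rho,\beta_iT^m)\sim1$. The same holds with $\rho^\vee$ in place of $\rho$.
\end{lemma}
\begin{proof}
We use Witte's non-commutative version \cite{Witte} of a theorem of Emerton and Kisin \cite{EK}. Let $B$ be a finite $\Zp$-algebra and $\mathcal F$ a perfect complex of \'etale sheaves of $B$-modules on a variety over $k$. The theorem says that the quotient of the $L$-function of $\mathcal F$ by that of its compactly supported \'etale cohomology, an element of $K_1(B[[x]])$, comes from $K_1(B[x])$.

Take $B=R/p^n$ and $\mathcal F=\pi_*\mathbb Z/p^n$ on $X-Z$, for every $n$. The value of the quotient at $\rho$ is then a rational function with no zero or pole in the closed unit disc. Frobenius has unit eigenvalues on \'etale cohomology, so this function is $\ell/\ell^u$.

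Substituting the matrix $T^mb$ for $x$ gives an element of $K_1(\cR/p^n)$. So there is $u_n\in\cR^\times$ with $\Det(u_n)$ congruent to our product modulo $p^n$. A limit point of $(u_n)$ in the compact group $\cR^\times$ gives the first claim. The second follows by applying the anti-involution $\sigma\mapsto\sigma^{-1}$ of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oneslope}]
Condition (1) of Definition \ref{adm} follows from (C1)--(C3), and condition (2) from Lemmas \ref{stalks} and \ref{free}.

The pencil $\bK(Y,D^-(-Z))$ is acyclic at $T=0$, and its $\zeta$-function is $\prod_i\ell(\rho,\beta_iT^d)$. By Lemmas \ref{unitpart} and \ref{witte}, its defect is trivial.

By (C2), (C3) and the functional equation,
\[
\zeta\big(\bK(Y,D^+)\big)=\prod_ie(\rho,\beta_iT^d)\,\ell(\rho^\vee,\beta_i^{-1}T^{-d}).
\]
This pencil is acyclic at $T=\infty$, by Lemma \ref{stalks}(2). Its $\zeta$-function with respect to the coordinate $1/T$ is $\prod_i\ell(\rho^\vee,\beta_i^{-1}T^{-d})$. In that coordinate, Lemmas \ref{unitpart} and \ref{witte} show that this product represents $\ch(\bK(Y,D^+))$. Dividing gives the formula.
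\end{proof}

\section{The ``Finite Level'' Case}\label{s4}

We return to the notation of \S1. Let $F/K$ be finite, Galois with group $G$, and unramified outside $S$.

\begin{theorem}\label{finite}
There is a square matrix $\Theta\in M_a(R)$ such that $\nabla(F)\cong R^a/R^a\Theta$ and $\det\rho(\Theta)=\cL(\rho^\vee)$ for every representation $\rho$ of $G$.
\end{theorem}

Let $D$ be the log Dieudonn\'e crystal of $A$ on $(X,Z)$, so that $\Lie D=\Lie\cA$. We need the comparison theorem \cite[Theorems 1.1 and 1.2]{TV} in the following form.

\begin{enumerate}
\item[(C4)] On $X-S$, the fibre of $\iota-\varphi$ on $\cK_n(D(-\Sigma))$ is canonically isomorphic to $\mathcal F_n$. On $X-Z$ this is the comparison isomorphism for the $p$-divisible group $A[p^\infty]$, which is functorial in the group.
\end{enumerate}

The sequence \eqref{ord} gives an exact sequence $0\to D^+\to D\to D^-\to0$ on $(X^o,S)$, where $D^\pm$ is the crystal of $\cG^\pm$. Only the bad places $v\in S$ need comment. Over the completion at $v$, the crystal $D$ is by construction an extension of the crystal of an \'etale group by that of the Raynaud group. The $p$-divisible group of the latter is an extension of an \'etale group by $\cG^+$. So $D/D^+$ is locally free, with $\mathsf F/p$ an isomorphism. Its residue $N$ satisfies $N\mathsf F=p\mathsf FN$, and therefore vanishes. Thus $D/D^+$ comes from a lisse sheaf, which is $\mathbb V^-$ because it is so generically.

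Let $Y^h$ be the henselization of $Y$ along $S$. Put $\bB^+=\bK(Y^h,D^+)$ and $\bB^-=\bK(Y^h,D^-(-S))$, and form the homotopy fibre products
\[
\bP=\bK(Y,D(-\Sigma))\times_{\bK(Y^h,D^-)}\bB^-,\qquad
\bB=\bK(Y^h,D)\times_{\bK(Y^h,D^-)}\bB^-.
\]
We have an exact triangle $\bB^+\to\bB\to\bB^-$ and a restriction map $\bP\to\bB$.

\begin{lemma}\label{P}
The cone of $\bP\to\bB$ is c.t., the pencil $\bP$ is admissible, and $\bP|_0=R\Gamma(Y,\pi^*\cE)[-1]$. Moreover,
\[
\zeta(\bP)(\rho)=L_Z(A,\rho,T/p)\prod_{v\in S}\prod_{i=1}^g\frac{P_v(\rho,\alpha_{v,i}T^{d_v})}{P_v(\rho,\alpha_{v,i}q_v^{-1}T^{d_v})}.
\]
\end{lemma}
\begin{proof}
Modulo $p$, the fibre of $\bP\to\bB$ is the cohomology of $Y$ with coefficients in the extension by zero of $\cK_1(D(-\Sigma))$ from $Y-S$. It is c.t.\ by Lemma \ref{free}. The formula for $\bP|_0$ follows from (C1), since $\Lie D^-=0$.

The map $\bK(Y,D(-Z))\to\bP$ has the same cone as $\bK(Y^h,D^+(-S))\to\bK(Y^h,D^+)$. So (C2) and (C3) give coherence and the formula for $\zeta(\bP)$.

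By Lemma \ref{stalks}, we have $\bB^-|_c=0$ and $\bB^+|_c=R\Gamma(Y^h-S,\mathcal S^c(D^+))$. The latter is c.t.\ by Lemma \ref{free}. Hence $\bB|_c$ and $\bP|_c$ are c.t.
\end{proof}

\begin{lemma}\label{selmer}
For every $n$ there is an isomorphism $\bP|_1\otimes^L\mathbb Z/p^n\cong C_n(F)$ in the derived category of $R$. The complex $C_1(F)$ has cohomology only in degrees $1$ and $2$.
\end{lemma}
\begin{proof}
Let $\mathcal S_n(\cdot)$ be the fibre of $\iota-\varphi$ on $\cK_n(\cdot)$. By d\'evissage, Lemma \ref{stalks} holds for $\mathcal S_n$. By part (1) of that lemma,
\[
\bP|_1\otimes^L\mathbb Z/p^n=\fib\big(R\Gamma(Y,\mathcal S_n(D(-\Sigma)))\to R\Gamma(Y^h,\mathcal S_n(D^-))\big).
\]
Now remove $S$ from both $Y$ and $Y^h$. By excision, this changes the fibre by the cohomology of $\mathcal S_n(D^+)$ with supports in $S$, which vanishes by part (2). On $Y-S$ all the complexes are pulled back from $X-S$. So (C4) identifies the new fibre with $C_n(F)$, equivariantly.

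We know that $H^0(C_1(F))=0$. The curve $Y-S$ is affine, so on a global lift each of its two crystalline complexes is a two-term complex of coherent sheaves. Hence $R\Gamma(Y-S,\mathcal F_1)$ lies in degrees at most $2$. The fields $F_w$ have $p$-cohomological dimension $1$, so $C_1(F)$ also lies in degrees at most $2$.
\end{proof}

\begin{lemma}\label{key}
We have $\ch(\bP)\sim\cL(\rho,T)$.
\end{lemma}
\begin{proof}
For $v\in S$, a uniformizer in $K$ identifies the henselization of $X$ at $v$ with that of $X_v=\mathbb P^1_{k_v}$ at $0$. By the theorem of Katz and Gabber \cite[Theorem 1.4.1]{Katz}, there is a $G$-cover $Y_v\to X_v$ that is \'etale outside $Z_v=\{0,\infty\}$, is tame over $\infty$, and has the same henselization over $0$ as $Y$ has over $v$. Note that $G_p$ acts freely on $Y_v$ away from the fibre over $0$.

On the henselization at $v$, the sheaves $\mathbb V^\pm$ are pulled back from $k_v$. They therefore define crystals $D_v^\pm$ on $X_v$. Put
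\[
\bQ^+=\bigoplus_{v\in S}\bK(Y_v,D_v^+),\qquad\bQ^-=\bigoplus_{v\in S}\bK(Y_v,D_v^-(-Z_v)).
\]
These are admissible by Theorem \ref{oneslope}. The restriction maps $\bQ^\pm\to\bB^\pm$ have c.t.\ cones by Lemma \ref{free}. Hypothesis (i) of Theorem \ref{local} holds because $\Lie D^-=0$. Hypothesis (ii) holds because, by (C1), its two arrows are restriction maps in coherent cohomology.

Let $e_v$ be the monomial of \S\ref{s3} for $(X_v,Z_v)$ and $k=k_v$. Put $\xi=\sum_v[R\Gamma(Y_v,\cO)]\in G_0(\Fp[G])$. Theorems \ref{local} and \ref{oneslope} give
\begin{equation}\label{first}
\delta(\bP)\sim\ch(x)\prod_{v,i}e_v(\rho,\alpha_{v,i}T^{d_v})^{-1},\qquad x\mapsto g\xi-[R\Gamma(Y,\pi^*\cE)].
\end{equation}
We repeat the argument for the group $\mu_{p^\infty}$ on $(X,S)$ in place of $A$; now $\bB^-=\bQ^-=0$. In this case Theorem \ref{oneslope} also computes the global defect. If $e$ is the monomial for $(X,S)$ and $k=\Fp$, we obtain
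\begin{equation}\label{second}
e(\rho,T)^{-1}\sim\ch(x')\prod_ve_v(\rho,T^{d_v})^{-1},\qquad x'\mapsto\xi-[R\Gamma(Y,\cO)].
\end{equation}

In $K_0(X)$, the class $[\cE]-g[\cO_X]$ is that of a divisor of degree $\deg\cE$ supported outside $S$. For $v\notin S$, the ring of the fibre $\pi^{-1}(v)$ is free of rank $d_v$ over $\Fp[G]$. Since the Cartan map is injective, it follows that $x-gx'=-\deg\cE\cdot[\Fp[G]]$.

By the conductor formula on $X_v$, the monomial $e_v(\rho,\cdot)$ has degree
\[
-2\dim\rho+\sum_{z\in Z_v}\big(a_z(\rho)+\dim\rho^{I_z}\big)=\sw_0(\rho)+\sw_\infty(\rho)=\sw_v(\rho).
\]
Dividing \eqref{first} by the $g$-th power of \eqref{second}, we find
\[
\delta(\bP)\sim p^{-\deg\cE\cdot\dim\rho}\,e(\rho,T)^{-g}\prod_{v,i}\alpha_{v,i}^{-\sw_v(\rho)}.
\]
Now multiply by $\zeta(\bP)$, and use $a_v(\rho)=\sw_v(\rho)+\dim\rho-\dim\rho^{I_v}$ together with
\[
P_v(\rho,\alpha T^{d_v})=\alpha^{\dim\rho^{I_v}}\det\big({-T^{d_v}}\Fr_v\mid\rho^{I_v}\big)\,P_v(\rho^\vee,\alpha^{-1}T^{-d_v}).
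\]
The result is $\ch(\bP)\sim u^{\dim\rho}\cL(\rho,T)$, where $u=\prod_{v,i}\alpha_{v,i}\in\Zp^\times$. As $u^{\dim\rho}=\Det(u)(\rho)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
The perfect complex $\bP\otimes\cR$ reduces to $C_1(F)$ modulo $(p,T-1)$. Since $\Fp[G]$ is self-injective, Lemma \ref{selmer} shows that a minimal projective representative of $\bP\otimes\cR$ lies in degrees $1$ and $2$. Its two terms are isomorphic. After adding an acyclic complex, it has the form $[\cR^a\xrightarrow{\Phi}\cR^a]$ with $a\ge1$.

By Lemma \ref{key}, we can multiply a row of $\Phi$ by a unit so that $\det\rho(\Phi)=\cL(\rho,T)$ for all $\rho$. Let $\Theta$ be obtained from $\Phi$ by setting $T=1$, transposing, and applying $\sigma\mapsto\sigma^{-1}$ to the entries. Then $\det\rho(\Theta)=\cL(\rho^\vee)$.

By Lemmas \ref{control} and \ref{selmer}, $\Sel(F)[p^n]$ is the kernel of $\Phi|_{T=1}$ on $(R/p^n)^a$. Dually, $\nabla(F)/p^n\cong(R^a/R^a\Theta)/p^n$ for every $n$. The sets of such isomorphisms are finite and nonempty, so their projective limit is nonempty.
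\end{proof}

\section{The General Case}

Before proving Theorem \ref{main}, we record its commutative and non-commutative forms.

\begin{corollary}\label{fitt}
In the setting of Theorem \ref{main}, suppose that $\Gamma$ is abelian. There is a unique $\cL_{A/L}\in\Lambda$ with $\chi(\cL_{A/L})=\cL(\chi^{-1})$ for every character $\chi$ of finite order, and
\[
\Fitt^0_\Lambda\nabla(L)=\varprojlim_F\Fitt^0_{\Zp[\Gal(F/K)]}\nabla(F)=\langle\cL_{A/L}\rangle.
\]
If $\cL_{A/L}$ is not a zero-divisor, then $\nabla(L)$ is torsion and has projective dimension at most $1$.
\end{corollary}

Indeed, we take $\cL_{A/L}=\det\Theta$. The ideal it generates is compact, so it is the limit of its images at finite level. This applies to $\Zp^{\aleph_0}$-extensions, and in particular to the towers of \cite{BP} when $A$ is ordinary at their ramified places.

\begin{corollary}
In the setting of Theorem \ref{main}, suppose that $\Gamma$ is a $p$-adic Lie group and that $\nabla(L)$ is torsion for an Ore set $\mathfrak S$ of non-zero-divisors of $\Lambda$. Then $\Theta$ defines a class in $K_1(\Lambda_{\mathfrak S})$ whose boundary is $[\nabla(L)]$.
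\end{corollary}

Here $\Theta$ is surjective, hence invertible, over the Noetherian ring $\Lambda_{\mathfrak S}$. This is the main conjecture for $\nabla(L)$ in the form proposed in \cite{CFKSV}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $F_0$ be the fixed field of an open normal pro-$p$ subgroup of $\Gamma$. Let $F$ run over the finite Galois extensions of $K$ with $F_0\subset F\subset L$. Choose elements $x_1,\dots,x_a\in\nabla(L)$, with $a\geq1$, whose images generate $\nabla(F_0)$. By Lemma \ref{control} and Nakayama's lemma, their images generate every $\nabla(F)$.

Let $N_F\subset\Zp[\Gal(F/K)]^a$ be the module of relations among these images. Let $\mathcal M_F$ be the set of $a\times a$ matrices $\Theta_F$ whose rows generate $N_F$ and which satisfy $\det\rho(\Theta_F)=\cL(\rho^\vee)$ for all representations $\rho$ of $\Gal(F/K)$.

By Theorem \ref{finite} and Lemma \ref{square}, the set $\mathcal M_F$ is nonempty. It is compact, because generation of $N_F$ can be tested in the finite module $N_F/pN_F$. For $F\subset F'$, the natural projection maps $\mathcal M_{F'}$ into $\mathcal M_F$, by Lemma \ref{control} and the right exactness of coinvariants.

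So there is a matrix $\Theta\in\varprojlim\mathcal M_F\subset M_a(\Lambda)$, and it has the required determinants. Projective limits are exact on compact modules, so $\Lambda^a/\Lambda^a\Theta=\varprojlim\nabla(F)=\nabla(L)$.
\end{proof}

\appendix

\section{Square Presentations}

\begin{lemma}\label{square}
Let $R=\Zp[G]$ and $N=R^b/R^b\Theta$, with $\Theta\in M_b(R)$. The kernel of any surjection $R^a\to N$, with $a\geq1$, is generated by the rows of a matrix $\Theta'\in M_a(R)$ with $\Det\Theta'=\Det\Theta$.
\end{lemma}
\begin{proof}
Let $P\to N$ be a projective cover, with kernel $J$. We can write $R^b=P\oplus Q$ and $R^a=P\oplus Q'$, where $Q$ and $Q'$ map to zero in $N$. The image of $\Theta$ is $J\oplus Q$. Lifting $Q$ through $\Theta$, we write the source of $\Theta$ as $P'\oplus Q$, where $P'$ maps onto $J$ and $Q$ maps identically. By the Krull--Schmidt theorem, $P'\cong P$.

Thus, up to an automorphism of its source, $\Theta=\theta\oplus1_Q$, where $\theta$ is an endomorphism of $P$ with image $J$. The matrix of $\theta\oplus1_{Q'}$ has the required image. Its determinant function differs from $\Det\Theta$ by that of a unit of $R$, which we absorb into the first row.
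\end{proof}

\section{An Application to the Classical Main Conjecture}

Let $L/K$ be a $\Zp^d$-extension ramified exactly at $S$. Let $X_L$ be the Pontryagin dual of the usual Selmer group $\mathrm{Sel}_{p^\infty}(A/L)$. The characteristic ideal of a non-torsion module is taken to be zero. We restore the Euler factors at $\Sigma$ by setting
\[
\cL^\circ_{A/L}=\cL_{A/L}\Big/\prod_{v\in\Sigma}q_v^gP_v(A,q_v^{-1}\Fr_v^{-1}).
\]
Its values are given by \eqref{Lvalue}, with $S$ in place of $Z$ and $\Lie\cA$ in place of $\cE$.

Let $\Gamma_v$ be the decomposition group and $c_v$ the Tamagawa number at $v$. If $v\in S$ and $\Gamma_v\cong\Zp$, let $\gamma_v$ be a generator of $\Gamma_v$ lifting Frobenius, and let $f_v$ be the residue degree of $L/K$ at $v$, which is finite. Put
\[
\dagger=\prod_{v\notin S,\ \Gamma_v=0}c_v\ \cdot\prod_{v\in S,\ \Gamma_v\cong\Zp}\ \prod_{i:\ \alpha_{v,i}^{f_v}=1}(\gamma_v-\alpha_{v,i}).
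\]

\begin{theorem}\label{classical}
We have $\cL^\circ_{A/L}\in\Lambda$ and
\[
\dagger\cdot\operatorname{char}_\Lambda(X_L)=\langle\cL^\circ_{A/L}\rangle.
\]
If $g=1$ and $p\geq5$, then an element with the same interpolation property exists, and satisfies this equality, with no assumption on the reduction of $A$ outside $S$.
\end{theorem}

For $g=1$, the factor $\dagger$ is Tan's. Writing $\varepsilon^{-1}$ as a Gauss sum turns our interpolation formula into his, up to a unit of $\Lambda$ and the involution $\gamma\mapsto\gamma^{-1}$; see \cite[\S1]{TTT}. The ideals generated by $\dagger$ and by Tan's $p$-adic $L$-function are stable under this involution \cite[Proposition 4.2.3]{Tan}. So Theorem \ref{classical} removes the $\mu$-hypothesis from Theorem \ref{TTT} for odd $p$. For $p\ge5$, it proves Tan's conjecture for every ordinary elliptic curve and every ramified $\Zp^d$-extension to which the conjecture applies.

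\begin{proof}[Proof of Theorem \ref{classical}]
Assume first that $A$ is semistable, and let $F\subset L$ be finite over $K$. For $w\mid\Sigma$, the cone of $R\Gamma(\cO^h_w,\cA^\Sigma)\to R\Gamma(F^h_w,A)$ has $H^0=\mathcal N(k_w)$ and $H^1=H^1(F_w,A)$. These groups are torsion, so there is an exact sequence
\begin{equation}\label{compare}
\begin{aligned}
0\to A(F)[p^\infty]&\to\bigoplus_{w\mid S}\cG^-(F_w)\oplus\bigoplus_{w\mid\Sigma}\mathcal N(k_w)[p^\infty]\to\Sel(F)\\
&\to H^1_{\rm fl}(Y-Z,A[p^\infty])\to\bigoplus_{w\mid S}H^1(F_w,\cG^-)\oplus\bigoplus_{w\mid\Sigma}H^1(F_w,A).
\end{aligned}
\end{equation}

At $w\mid S$, the local condition imposed here is the image of $H^1(F_w,\cG^+)$. The points of the formal group have finite index in $A(F_w)$, so the Kummer condition is the image of $H^1(\cO_w,\cG^+)$. The valuation embeds $H^1(F_w,\cG^+)/H^1(\cO_w,\cG^+)$ into $\mathbb V^+_v\otimes\Qp/\Zp$, and restriction multiplies it by the ramification index. These indices are unbounded powers of $p$. Hence the two conditions agree in the limit over $F$, and the kernel of the last map in \eqref{compare} becomes $\mathrm{Sel}_{p^\infty}(A/L)$.

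The group $A(L)[p^\infty]$ embeds in $\cG^-(L_w)$ for $w\mid S$, so it is fixed by inertia at $w$. If $d=1$, it is therefore defined over a finite layer, and is finite. If $d\geq2$, its dual is finitely generated over $\Zp$. In both cases the dual is pseudo-null.

The dual of the local term at $v$ is induced from a $\Gamma_v$-module that is finitely generated over $\Zp$. Its characteristic ideal is as follows.
\begin{itemize}
\item Let $v\in S$. If $\Gamma_v$ has rank at least $2$, the ideal is trivial. Otherwise $\gamma_v$ acts on the Tate module of $\cG^-(L_w)$ with eigenvalues the $\alpha_{v,i}$ such that $\alpha_{v,i}^{f_v}=1$. This multiset is stable under inversion, and we obtain the factor of $\dagger$ at $v$.
\item Let $v\in\Sigma$ and $\Gamma_v=0$. The ideal is generated by $|\mathcal N(k_v)|=c_vq_v^gP_v(A,q_v^{-1})$.
\item Let $v\in\Sigma$ and $\Gamma_v\cong\Zp$. The ideal is generated by $\prod(\beta-\Fr_v^{-1})$, taken over the Frobenius eigenvalues $\beta$ of the abelian part of $\cA_{k_v}$ with $|\beta-1|_p<1$. These eigenvalues are permuted by $\beta\mapsto q_v/\beta$ before the condition is imposed, so the product equals $q_v^gP_v(A,q_v^{-1}\Fr_v^{-1})$ up to a unit.
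\end{itemize}
Since $\operatorname{char}_\Lambda\nabla(L)=\langle\det\Theta\rangle=\langle\cL_{A/L}\rangle$, the first assertion follows from \eqref{compare}.

Now let $g=1$ and $p\geq5$, and allow additive reduction outside $S$. Choose $f\in K$ that is a unit at $S$ and a uniformizer at every additive place. The field $K'=K(\mu_{12},f^{1/12})$ is Galois over $K$, with group $H$ of order prime to $p$. It is unramified at $S$, and $A_{K'}$ is semistable. Let $h\colon X'\to X$ be the corresponding cover. Enlarge $\Sigma$ to contain its branch locus, let $\Sigma'$ be the reduced preimage of $\Sigma$, and let $\cA'$ be the connected N\'eron model over $X'$. Define
\[
\cA^\Sigma=(h_*\cA'^{\Sigma'})^H,\qquad\cE=\big(h_*\Lie(\cA')(-\Sigma')\big)^H.
\]
In the same way, define $\cK_n(D(-\Sigma))$ and $\cK_n(D(-Z))$ by pushing forward from the smooth curve $Y\times_XX'$ and taking $H$-invariants.

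Nothing changes over $X-\Sigma$. Since $|H|$ is prime to $p$, the invariants are cut out by an idempotent, so (C1), (C2) and (C4) pass to them. These are the only properties at $\Sigma$ used in \S\ref{s4}. Hence Theorem \ref{main} holds with the new definitions.

At a semistable place of $\Sigma$, the new $\cA^\Sigma$ and $\cE$ agree with the old ones. At an additive place $v$, take a minimal equation $y^2=x^3+ax+b$. The semistable model is obtained by setting $(x,y)=(u^2x',u^3y')$, where $v(u)=\min(v(a)/4,v(b)/6)$ lies strictly between $0$ and $1$. Thus $\Lie\cA'=u^{-1}h^*\Lie\cA$, and so $\cE=\Lie\cA$ near $v$.

The stalk of $\cA^\Sigma$ at $v$ consists of the points with $v(x)<2v(u)$. It is a $\mathbb Z_{(p)}$-module containing the stalk of $\cA$ with index at most $4$, so the two stalks are equal. The local term at $v$ in \eqref{compare} is then the $p$-part of the component group, which is trivial. Also $P_v(A,x)=1$, and $c_v$ is a $p$-adic unit. The computation above therefore applies with the additive places omitted from the product that defines $\cL^\circ_{A/L}$.
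\end{proof}

\end{document}
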